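# Positive entropy for Reeb flows of pseudo-Anosov open books, without holomorphic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alves, Colin and Honda proved that every Reeb flow on a closed contact 3-manifold has positive topological entropy, provided that the contact structure is supported by a pseudo-Anosov open book with connected binding and fractional Dehn twist coefficient $k/n$, $k\ge5$. We give a short proof in which the only analytic tool is the finite-dimensional saddle point theorem. It works for all $k\ge2$, which is optimal, and for any number of binding components.

## 1. Introduction

Forms, functions and vector fields are smooth. An open book $(S,h)$ of a closed connected 3-manifold $M$ *supports* a positive contact structure $\xi$ if $\xi$ has a contact form $\beta$ whose Reeb field $R_\beta$ is positively transverse to the interiors of the pages and positively tangent to the binding.

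Suppose that $h$ is freely isotopic to a pseudo-Anosov homeomorphism with stretch factor $\lambda>1$. At a component of $\partial S$ with $n$ stable prongs, the fractional Dehn twist coefficient has the form $c=k/n$ with $k\in\mathbb Z$. Its definition says that, on the corresponding boundary torus of the mapping torus, the curves swept out by the prongs have homological direction
$$(\text{meridian})+c\cdot(\text{boundary of a page}).$$
Thus the curves swept out by the stable prongs meet the meridian $|k|$ times in total.

**Theorem.** *Suppose that $(S,h)$ supports $\xi$ and that $k\ge2$ at every component of $\partial S$. Then $\xi$ has a contact form $\alpha_1$ such that, for every function $f>0$ on $M$,*
$$h_{\rm top}(R_{f\alpha_1})\ \ge\ \frac{\log\lambda}{9\max f}.$$
*In particular, every Reeb flow of $\xi$ has positive topological entropy.*

### Previous results

Alves, Colin and Honda [ACH] proved positivity of entropy for connected binding and $k\ge5$. Their proof uses Legendrian contact homology with abstract perturbations and a direct limit over contact forms. It also uses the contact forms and the holomorphic curve estimates of Colin and Honda [CH], who had obtained exponential growth of contact homology for $k\ge3$.

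Alves [A] gave a criterion for positive entropy in terms of cylindrical contact homology. Zung [Z] modelled pseudo-Anosov flows by stable Hamiltonian structures. Using symplectic field theory, he obtained the Weinstein conjecture for $k\ge2$ on rational homology spheres; see [BTZ] for further developments. Colin, Dehornoy and Rechtman [CDR] proved positivity of entropy for *nondegenerate* Reeb flows on non-graph manifolds, using embedded contact homology. All these results rest on holomorphic curves.

### What is new

The proof below uses no holomorphic curves, no Floer-type homology, no genericity argument, and none of the entropy theorems of Yomdin, Newhouse or Katok. It uses no result of [ACH] or [CH]. It also lowers $5$ to $2$ and allows disconnected binding.

As in [ACH], we count trajectories between two curves in a page. We first do this for a model flow $R$, a blown-up pseudo-Anosov flow which need not be a Reeb flow. This flow is Hamiltonian for a symplectic form on $(0,\infty)\times M$. The key observation is that the universal cover of this symplectic manifold embeds in standard $\mathbb R^4$ by an explicit formula, with the two curves giving affine Lagrangian planes. A minimax argument in $\mathbb R^4$ then transfers each trajectory of $R$ to other Hamiltonian flows. Every Reeb flow of $\xi$ arises in a limit of such flows, and the growth rate we use is upper semicontinuous.

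### Quoted results

Apart from textbook facts (Gray stability, Moser's method, Poincaré recurrence, and the Poincaré–Hopf and Schoenflies theorems), we use two classical theorems. Neither involves contact geometry.

**Theorem A.** *Let $\psi$ be a pseudo-Anosov homeomorphism of a closed oriented surface, with a finite invariant set $Z$ of marked points containing all singular points. (One-pronged marked points are allowed.) Blow up each point of $Z$ to its circle of directions, and let $M_0$ be the mapping torus. On each boundary torus choose a slope whose total intersection number with the curves swept out by the stable prongs is at least $2$.*

1. (Fried [F]; see also [LMT, Remark 3.4].) *The boundary tori can be fibred by circles of these slopes transverse to the suspension flow. Collapsing the circles gives the Dehn filling $M'$, with a topological pseudo-Anosov flow whose orbits are the images of the suspension orbits. In particular, every orbit has at least two stable prongs.*
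2. (Fenley–Mosher [FM, Proposition 4.1]; see also [BM, §1.3].) *The universal cover of $M'$ is homeomorphic to $\mathcal O\times\mathbb R$, where $\mathcal O$ is a plane and the lifted orbits are the vertical lines. The stable and unstable foliations project to transverse singular foliations of $\mathcal O$.*

**Theorem B** (saddle point theorem, [R, Theorem 4.6]). *Let $\mathcal A$ be a $C^1$ function on a finite-dimensional space $E^-\oplus E^+$, with $E^-\neq0$. Suppose that every sequence along which $\mathcal A$ is bounded and $d\mathcal A\to0$ is bounded. If $\max_{\partial U}\mathcal A<\inf_{E^+}\mathcal A$ for some bounded neighbourhood $U$ of $0$ in $E^-$, then $\mathcal A$ has a critical point.*

Our convention for Hamiltonian vector fields is $\iota_{X_H}\Omega=-dH$.

## 2. A semicontinuous lower bound for entropy

Let $X$ be a compactly supported vector field on a connected manifold $V$, and let $\Gamma$ be the deck group of the universal cover $\widetilde V$. Choose a nonempty compact set $D\subset\widetilde V$ whose image contains $\operatorname{supp}X$. Define the finite set
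$$\Gamma_X(T)=\{g\in\Gamma:\text{ some lifted trajectory of duration}\le T\text{ runs from }D\text{ to }gD\}.$$
Cutting trajectories at time $T$ gives $\Gamma_X(T+T')\subset\Gamma_X(T)\,\Gamma_X(T')$. By subadditivity,
$$\gamma(X):=\lim_{T\to\infty}\tfrac1T\log|\Gamma_X(T)|=\inf_{T>0}\tfrac1T\log|\Gamma_X(T)|.$$
Over $\operatorname{supp}X$, any choice of $D$ is covered by finitely many translates of any other choice. Hence $\gamma(X)$ does not depend on $D$, and it is invariant under diffeomorphisms.

**Lemma 1.**

(a) *If $X_i\to X$ in $C^1$, with supports in a common compact set, then $\limsup\gamma(X_i)\le\gamma(X)$.*

(b) *If $V$ is closed, then $\gamma(X)\le h_{\rm top}(X)$.*

*Proof.* (a) Use the same $D$ for all the fields, and fix $T$. The compact set swept out by $D$ under $X$ up to time $T$ has a neighbourhood that meets no further translates of $D$. So $\Gamma_{X_i}(T)\subset\Gamma_X(T)$ for large $i$. Now use the formula for $\gamma$ as an infimum.

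(b) This is the classical argument of Manning and Bowen (see [B]). Fix a Riemannian metric and a number $\delta>0$ less than its injectivity radius. Let $E_T$ be a $(T,\delta)$-separated set of maximal size. Up to time $T$, each lifted trajectory starting in $D$ stays $\delta$-close to a lift of the trajectory of some point of $E_T$. There are $O(|E_T|)$ such lifts starting within $\delta$ of $D$, and each comes within $\delta$ of $O(1+T)$ translates of $D$. Hence $|\Gamma_X(T)|=O((1+T)|E_T|)$. ∎

## 3. Trajectories between two planes in $\mathbb R^4$

Give $\mathbb R^4$ coordinates $q=(\tau,x)$ and $p=(s,y)$, and the symplectic form $d(s\,d\tau+y\,dx)$. The next lemma is an interlinking statement of the kind studied by Entov and Polterovich [EP]. We prove it with a discrete action functional, in the spirit of Chaperon [C].

**Lemma 2.** *Let $m,b>0$ and $T>mb$. Let $H:\mathbb R^4\to\mathbb R$ be bounded with bounded differential. Suppose that $H=0$ for $s\le0$ and $H=1$ for $s\ge b$. Then $X_H$ has a trajectory of duration $T$ from $\{\tau=0,\ y=0\}$ to $\{\tau=m,\ x=0\}$.*

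*Proof.* Replace $H$ by $TH$, so that $H=T$ for $s\ge b$ and we seek a trajectory of duration $1$. Let $C$ be a bound for $|dH|$.

Fix $N\ge2$. On sequences $q_0,\dots,q_N,p_1,\dots,p_N$ in $\mathbb R^2$ with $\tau_0=0$ and $q_N=(m,0)$, consider
$$\mathcal A=\sum_{j=1}^N p_j\cdot(q_j-q_{j-1})-\frac1N\sum_{j=1}^N H(q_j,p_j).$$
Put $\mathbf e=(1,0)$ and $E=\{z\in(\mathbb R^2)^N:\sum z_j\cdot\mathbf e=0\}$, with inner product $\langle z,w\rangle=\frac1N\sum z_j\cdot w_j$. The formulas
$$p_j=\sigma\mathbf e+z_j,\qquad N(q_j-q_{j-1})=m\mathbf e+w_j$$
parametrize our sequences by $(\sigma,z,w)\in\mathbb R\times E\times E$. In these variables,
$$\mathcal A=m\sigma+\langle z,w\rangle-\frac1N\sum H(q_j,p_j).$$
The last term is bounded and has bounded differential. So a bound on $d\mathcal A$ bounds $z$ and $w$, and a bound on $\mathcal A$ then bounds $\sigma$. This is the compactness hypothesis of Theorem B.

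Let $\delta=\min(m,T-mb)>0$ and choose $\mu>C^2/(2\delta)$. Consider the complementary subspaces
$$E^+=\{\sigma=0,\ w=\mu z\},\qquad E^-=\{w=-\mu z\}.$$
For $\sigma=-1,0,b$, the function $H(\cdot,\sigma\mathbf e)$ is the constant $0,0,T$ respectively, and $\frac1N\sum H(q_j,p_j)$ differs from this constant by at most $C\|z\|$. Therefore
$$\mathcal A\ge\mu\|z\|^2-C\|z\|\ge-\frac{C^2}{4\mu}\quad\text{on }E^+,$$
$$\mathcal A\le-\delta-\mu\|z\|^2+C\|z\|\le-\delta+\frac{C^2}{4\mu}<-\frac{C^2}{4\mu}\quad\text{on }E^-\cap\{\sigma=-1\text{ or }b\}.$$
Also $\mathcal A\to-\infty$ on $E^-\cap\{-1\le\sigma\le b\}$ as $\|z\|\to\infty$. So Theorem B applies to $U=\{-1<\sigma<b,\ \|z\|<L\}\subset E^-$ for large $L$.

At the resulting critical point, varying $p_j$ (for $1\le j\le N$), $q_j$ (for $1\le j<N$) and $x_0$ gives
$$N(q_j-q_{j-1})=\partial_pH(q_j,p_j),\qquad N(p_{j+1}-p_j)=-\partial_qH(q_j,p_j),\qquad y_1=0.$$
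Some $s_j$ lies in $[0,b]$, since otherwise $q_0=q_N$. Put $p_0=p_1$, and consider the polygonal path that passes through $(q_j,p_j)$ at time $j/N$. These paths are bounded and Lipschitz, uniformly in $N$. By Arzelà–Ascoli, a subsequence converges uniformly as $N\to\infty$. The limit solves Hamilton's equations with the required boundary conditions. ∎

## 4. The model flow

From now on we assume the hypotheses of the Theorem, and we fix a contact form $\beta$ as in the definition of support. The construction in this section is an explicit variant of Zung's blow-up [Z].

Collapse each component of $\partial S$ to a marked point. This gives a pseudo-Anosov map $\psi$ of a closed surface $\Sigma$. Let $Z$ consist of these points and the singular points. Then $\Sigma^\circ=\Sigma\setminus Z$ has a flat structure in which $\psi$ has derivative $\pm\operatorname{diag}(\lambda,\lambda^{-1})$. A point of $Z$ with $n$ stable prongs has cone angle $n\pi$, and $n\ge3$ unless the point comes from $\partial S$.

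**Smoothing the monodromy.** At each $z\in Z$ take flat polar coordinates $(r,\vartheta)$, with $\vartheta=0$ on a horizontal prong. Set
$$v=-\frac{\vartheta}{n\pi}\in\mathbb R/\mathbb Z,\qquad I=3+\frac{n\pi r^2}2.$$
The area form is $dv\wedge dI$. The linear flow $\operatorname{diag}(\lambda^t,\lambda^{-t})$ has a Hamiltonian proportional to $r^2\sin2\vartheta$, namely
$$G=\text{const}\cdot(I-3)\sin(2\pi nv).$$
Near $z$, the map $\psi$ is the time-one map of $G$, followed by a rotation $v\mapsto v+j/n$, $j\in\mathbb Z$, into the chart at $\psi(z)$.

These formulas also make sense for $I\le3$. Attach a collar $\{0\le I\le3\}$ at each puncture of $\Sigma^\circ$. Extend $\psi$ by the same recipe, after multiplying $G$ by a function of $I$ equal to $0$ for $I\le1$ and to $1$ for $I\ge2$. The flow of this Hamiltonian preserves the circle $I=3$ and each ray $v\in\frac1{2n}\mathbb Z$. The extended map is a rotation for $I\le1$. If $z$ does not come from $\partial S$, collapse the circle $I=0$ to a point. We obtain an area-preserving diffeomorphism of $S$.

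**Filling in the binding.** The mapping torus of this diffeomorphism carries the fibration coordinate $t\in\mathbb R/\mathbb Z$ and the suspension field $R$. The area form induces a closed 2-form $\omega$ with $\iota_R\omega=0$.

Near a boundary torus, on $I\le1$, the monodromy is $v\mapsto v+c$. So $\phi=v+ct\in\mathbb R/\mathbb Z$ is well defined. In the coordinates $(\phi,I,t)$,
$$R=\partial_t+c\,\partial_\phi,\qquad \omega=(d\phi-c\,dt)\wedge dI.$$
The prongs extend along the rays to $I=0$, where they sweep out orbits of $R$. By the definition of $c$, the circles $\phi=\text{const}$ in $\{I=0\}$ are therefore the meridians. Collapse them, taking $(\sqrt I,2\pi t)$ as polar coordinates. This gives $M$ with its open book, and $R$ and $\omega$ are smooth on $M$.

**A 1-form.** Choose a nonincreasing function $\rho(I)$, equal to $1$ near $0$ and to $0$ for $I\ge I_0$, where $0<I_0<1$. Put
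$$\theta=(1-\rho)\,dt+\frac\rho c\,d\phi$$
near each binding component, and $\theta=dt$ elsewhere. Direct computation gives
$$\theta(R)=1,\qquad\theta\wedge\omega>0,\qquad d\theta=\kappa\,\omega\ \text{ with }\kappa\ge0.\tag{1}$$
Here $\kappa=-\rho'/c$ near the binding and $\kappa=0$ elsewhere. The sign of $\kappa$ uses $c>0$.

On the binding we have $d\phi(R_\beta)>0$ and $\beta(R)>0$. Take $I_0$ so small that both inequalities hold for $I\le I_0$. Since $dt(R_\beta)>0$ off the binding, we get $\theta(R_\beta)>0$ everywhere. Hence
$$\theta\wedge d\beta>0,\qquad\beta\wedge d\theta=\kappa\,\beta(R)\,\theta\wedge\omega\ge0.\tag{2}$$

**The orbit space.** The tori $I=3$ cut $M$ into the manifold $M_0$ of Theorem A and finitely many invariant solid tori. Their meridians meet the stable prong curves $k\ge2$ times at the binding, and $n\ge3$ times at the other singularities. So Theorem A applies.

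Extend the collapse $M_0\to M'$ to a map $M\to M'$ by crushing meridian discs to points. This map induces an isomorphism of fundamental groups and sends orbits into orbits. We write $\Gamma=\pi_1(M)$ and give $\widetilde M$ a metric lifted from $M$.

**Lemma 3.** *The space $P$ of orbits of $R$ in $\widetilde M$ is diffeomorphic to $\mathbb R^2$, and $\widetilde M\to P$ is a principal $\mathbb R$-bundle.*

*Proof.* We show that the lifted flow is proper: trajectories with both ends in a given compact set have bounded duration.

Over $M_0$ this follows from Theorem A(2), because long trajectories map to long trajectories in $M'$, by compactness of $M_0$.

Theorem A(2) also shows that the core of each solid torus has infinite order in $\Gamma$. So each component of the preimage of the solid torus is its universal cover. In time $T$, a trajectory in the solid torus makes $c'T+O(1)$ turns along the core, for a constant $c'>0$. For an interior singularity this follows from $dt(R)=1$. For a binding component it holds with $c'=c$, because trajectories cannot cross the suspended rays $v\in\frac1{2n}\mathbb Z$. A compact set meets only finitely many of the lifted solid tori, so the flow is proper.

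A proper $\mathbb R$-action is free. So $P$ is a smooth simply connected surface and $\widetilde M\to P$ is a principal bundle. The map $M\to M'$ induces a continuous surjection $P\to\mathcal O$, so $P$ is not compact. ∎

## 5. Two curves in a page

**Lemma 4.** *There are immersed closed curves $\Lambda_+$ and $\Lambda_-$ in $\Sigma^\circ$, with slopes everywhere in $(0,\infty)$ and $(-\infty,0)$ respectively, and a number $\delta>0$, such that $|\psi^m(\Lambda_+)\cap\Lambda_-|\ge\delta\lambda^m$ for infinitely many $m\in\mathbb N$.*

*Proof.* Apply Poincaré recurrence to the straight-line flows on unit vectors of slopes $1$ and $-1$. It gives a point $o$ from which a ray of each slope returns arbitrarily close to $o$ with its original direction. Close up each ray by slightly bending a final stretch. We obtain curves $\Lambda_\pm$ containing the two diagonals of a small square $Q$ centred at $o$, with horizontal and vertical sides of length $a$.

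The rectangles $Q_m=\psi^m(Q)$ have width $\lambda^ma$ and height $\lambda^{-m}a$. The area of $Q\cap Q_m$ does not tend to $0$. Otherwise we could choose arbitrarily many $Q_m$ with arbitrarily small pairwise overlaps, in a surface of finite area.

Each component of $Q\cap Q_m$ is a rectangle of area at most $\lambda^{-m}a^2$. So for infinitely many $m$, the number of components is at least a fixed positive multiple of $\lambda^m$. At most eight components contain a corner of $Q$ or $Q_m$. Every other component has the full width of $Q$ and the full height of $Q_m$. There $\psi^m(\Lambda_+)$ runs from the left side to the right side and $\Lambda_-$ runs from top to bottom, so they meet. ∎

Place $\Lambda_\pm$ in the page $t=0$. Fix lifts $\widetilde\Lambda_\pm:\mathbb R\to\widetilde M$ and elements $g_\pm\in\Gamma$ with $\widetilde\Lambda_\pm(u+1)=g_\pm\widetilde\Lambda_\pm(u)$. Let $\ell_\pm:\mathbb R\to\mathcal O$ be their projections.

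**Lemma 5.**

(a) *The curves $\ell_\pm$ are injective, and $\ell_+$ meets each translate $g\ell_-$ at most once.*

(b) *The curves $\ell_\pm$ are proper.*

(c) *If $\ell_+$ meets $g\ell_-$, then for every $L$ the paths of length at most $L$ from $\widetilde\Lambda_+$ to $g\widetilde\Lambda_-$ all lie in one compact set.*

*Proof.* (a) Small discs in $\Sigma^\circ$ give charts on the complement of a discrete subset of $\mathcal O$. The transition maps have derivatives $\pm\operatorname{diag}(\lambda^j,\lambda^{-j})$. So there are four well-defined types of direction: horizontal, vertical, positive slope and negative slope. An arc has a given type if all its tangents do. Measure angles in any metric making the two foliations orthogonal.

Consider a disc in $\mathcal O$ whose boundary is piecewise smooth and avoids the discrete set. By Poincaré–Hopf, the tangent to the boundary turns, relative to the horizontal and including corners, through
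$$2\pi+\pi\sum_i(p_i-2)\ \ge\ 2\pi,$$
where the $p_i\ge2$ are the prong numbers of the enclosed points of the discrete set.

A loop formed by one arc of positive or negative slope, with one corner, turns through less than $\pi/2+\pi$. So there is no such simple loop, and $\ell_\pm$ are injective.

Next consider a loop formed by two arcs of different types. The angles of each type form a $\pi$-periodic family of intervals or points. A corner turns through less than $\pi$, so it advances the angle at most to the next interval of the other type. After both corners, the angle has advanced at most to the next interval of the original type. The total turning is thus less than $2\pi$, so there is no such simple loop. Hence *embedded arcs of different types meet at most once.*

(b) Every $z\in\mathcal O$ has arbitrarily small neighbourhoods bounded by finitely many horizontal and vertical segments. The curve $\ell_\pm$ meets each segment at most once. So if an end of $\ell_\pm$ accumulates at $z$, it converges to $z$.

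In that case $g_\pm$ fixes $z$. Since $g_\pm\ne1$ by (a), it acts near $z$ as a nonzero power of the return map of a closed orbit of the pseudo-Anosov flow. A point whose forward (or backward) iterates under such a map all stay near $z$ lies on a local prong of $z$. As $g_\pm^j\ell_\pm(u)=\ell_\pm(u+j)$, a whole end of $\ell_\pm$ would lie on these prongs. But $\ell_\pm$ is transverse to both foliations.

(c) Otherwise there are infinitely many integers $i$, and integers $j(i)$, for which $g_+^{-i}\,g\,g_-^{j(i)}$ lies in a fixed finite subset of $\Gamma$. Two of these elements coincide, so a nonzero power of $g_+$ preserves $g\ell_-$. It then fixes the unique point of $\ell_+\cap g\ell_-$, contradicting the injectivity of $\ell_+$. ∎

Each point of $\psi^m(\Lambda_+)\cap\Lambda_-$ is the end of an $R$-trajectory of duration $m$ from $\Lambda_+$ to $\Lambda_-$. This lifts to a trajectory from $\widetilde\Lambda_+$ to some $g\widetilde\Lambda_-$. By Lemma 5(a), at most one trajectory joins these two lifts. So different points give different double cosets $\langle g_+\rangle g\langle g_-\rangle$, and Lemma 4 yields:

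> **(∗)** For infinitely many $m$, there are at least $\delta\lambda^m$ double cosets $\langle g_+\rangle g\langle g_-\rangle$ such that an $R$-trajectory of duration $m$ runs from $\widetilde\Lambda_+$ to $g\widetilde\Lambda_-$.

## 6. Transferring the trajectories

Let $W=(0,\infty)\times M$, with first coordinate $s$. For $\varepsilon>0$ put
$$\Omega_0=\varepsilon\omega+d(s\theta).$$
This form is symplectic, since (1) gives $\Omega_0^2=2(\varepsilon+s\kappa)\,ds\wedge\theta\wedge\omega$.

**Proposition 6.** *Let $0<a<b$, and let $H:W\to\mathbb R$ equal $0$ for $s\le a$ and $1$ for $s\ge b$. Then its Hamiltonian field with respect to $\Omega_0$ satisfies $\gamma(X_H)\ge(\log\lambda)/b$.*

*Proof.* Take $m\ge1$ and $g$ as in (∗), and put $T=mb+1$. We will find a trajectory of $X_H$ in $\widetilde W$, of duration $T$, from
$$L_+=(0,\infty)\times\widetilde\Lambda_+\qquad\text{to}\qquad L_-=(0,\infty)\times g\widetilde\Lambda_-.$$

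*Step 1: embedding $\widetilde W$ in $\mathbb R^4$.* By Lemma 5 and the continuity of $P\to\mathcal O$, the curves $\widetilde\Lambda_+$ and $g\widetilde\Lambda_-$ project to properly embedded smooth lines in $P$. These lines meet exactly once, transversally. By Schoenflies, $P$ has global coordinates $(x,\eta)\in\mathbb R^2$ in which they are $\{\eta=0\}$ and $\{x=0\}$ respectively.

The closed forms $\omega$ and $d\theta$ have $R$ in their kernels, so they descend to $P$. Choose the sign of $\eta$ so that $\omega$ is a positive multiple of $d\eta\wedge dx$. Integrating in $\eta$ and using (1), we find functions $A,B$ on $P$ that vanish on $\{\eta=0\}$ and satisfy
$$\omega=d(A\,dx),\qquad d\theta=d(B\,dx),\qquad\partial_\eta A>0,\qquad\partial_\eta B\ge0.$$

Since $\widetilde M$ is simply connected, $\theta=d\tau+B\,dx$ for some function $\tau$. We have $d\tau(R)=1$, so $(\tau,x,\eta)$ is a diffeomorphism $\widetilde M\to\mathbb R^3$. Both $\theta$ and $B\,dx$ vanish on the tangents to the two lifted curves, so $\tau$ is constant on each. Normalize $\tau=0$ on $\widetilde\Lambda_+$. Then $\tau=m$ on $g\widetilde\Lambda_-$.

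Now put $y=\varepsilon A+sB$. Then $\partial_\eta y>0$ and
$$\Omega_0=d(s\,d\tau+y\,dx).$$
Thus $(\tau,x,s,y)$ identifies $\widetilde W$ symplectically with an open subset of $\mathbb R^4$ that is invariant under translation in $\tau$. Under this identification,
$$L_+=\{\tau=0,\ y=0,\ s>0\},\qquad L_-=\widetilde W\cap\{\tau=m,\ x=0\}.$$

*Step 2: cutting off $H$.* Fix a function $H_0(s)$ on $\mathbb R$, equal to $0$ for $s\le a$ and to $1$ for $s\ge b$. Let $\chi:\widetilde M\to[0,1]$ have compact support and satisfy $|d\chi|\le1$. The function $\chi(H-H_0)$ has compact support in $\widetilde W$. Extending it by zero, we can define
$$H_\chi=H_0+\chi\,(H-H_0)$$
on all of $\mathbb R^4$. Lemma 2 gives a trajectory of $H_\chi$, of duration $T$, from $\{\tau=0,\ y=0\}$ to $\{\tau=m,\ x=0\}$.

This trajectory is nonconstant, so it lies in $a\le s\le b$. In particular it starts on $L_+\subset\widetilde W$. The complement of $\widetilde W$ is invariant, because the flow there changes only $\tau$. So the trajectory stays in $\widetilde W$ and ends on $L_-$.

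On $[a,b]\times\widetilde M$, with the lifted product metric, $|dH_\chi|$ is bounded independently of $\chi$. The form $\Omega_0$ is lifted from the compact manifold $[a,b]\times M$, so the speed of the trajectory is also bounded independently of $\chi$. By Lemma 5(c), its projection to $\widetilde M$ lies in a compact set that does not depend on $\chi$. Choose $\chi$ equal to $1$ near that set. The trajectory is then a trajectory of $X_H$, as required.

*Step 3: counting.* In the definition of $\gamma(X_H)$, choose $D$ to contain both sets $[a,b]\times\widetilde\Lambda_\pm([0,1])$. The trajectory just found runs from some $g_+^iD$ to some $g\,g_-^jD$. So $\Gamma_{X_H}(T)$ meets the double coset of $g$. By (∗),
$$|\Gamma_{X_H}(mb+1)|\ge\delta\lambda^m$$
for infinitely many $m$. The proposition follows. ∎

## 7. Proof of the Theorem

By (1) and (2), after multiplying $\beta$ by a small positive constant we have
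$$|\beta\wedge\omega|\le\tfrac12\,\theta\wedge\omega,\qquad0<\beta\wedge d\beta\le\tfrac12\,\theta\wedge d\beta.\tag{3}$$
Again by (1) and (2), the forms $\beta+\sigma\theta$ are contact for $0\le\sigma\le1$. By Gray stability, we may therefore assume that $\xi$ is the kernel of $\alpha_1=\theta+\beta$.

**Replacing $\theta$ by $\alpha_1$.** Fix $\varepsilon>0$. For $0\le\sigma\le1$, put $\alpha_\sigma=\theta+\sigma\beta$ and
$$\Omega_\sigma=\varepsilon\omega+d(s\alpha_\sigma)=ds\wedge\alpha_\sigma+\nu,\qquad\text{where }\ \nu=(\varepsilon+s\kappa)\,\omega+s\sigma\,d\beta.$$
On each slice $\{s\}\times M$ we have $\theta\wedge\nu>0$, and (3) gives
$$|\beta\wedge\nu|\le\tfrac12\,\theta\wedge\nu\le\alpha_\sigma\wedge\nu.\tag{4}$$
In particular, every $\Omega_\sigma$ is symplectic.

Define Moser's vector field $Y_\sigma$ by $\iota_{Y_\sigma}\Omega_\sigma=-s\beta$. Restricting this equation to a slice and wedging with $\nu$ gives
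$$ds(Y_\sigma)\,\alpha_\sigma\wedge\nu=-s\,\beta\wedge\nu.$$
By (4), $|ds(Y_\sigma)|\le s$. So the flow of $Y_\sigma$ exists, forwards and backwards, for $0\le\sigma\le1$, and it changes $\log s$ by at most $1$. Its time-one map is a diffeomorphism $\Psi$ of $W$ with
$$\Psi^*\Omega_1=\Omega_0,\qquad s/3\le s\circ\Psi\le3s.$$

**Letting $\varepsilon\to0$.** Let $\alpha=f\alpha_1$ with $f>0$, and put $r=s/f$. Then $\Omega_1=\varepsilon\omega+d(r\alpha)$. Choose a function $F(r)$ with $F=0$ for $r\le1$, $F=1$ for $r\ge3$, and $0\le F'\le1$. Let $X_\varepsilon$ be its Hamiltonian field with respect to $\Omega_1$.

The function $F\circ\Psi$ vanishes for small $s$ and equals $1$ for $s\ge9\max f$. The map $\Psi$ conjugates its $\Omega_0$-Hamiltonian field to $X_\varepsilon$. Proposition 6 therefore gives
$$\gamma(X_\varepsilon)\ge\frac{\log\lambda}{9\max f}\qquad\text{for every }\varepsilon>0.$$

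The fields $X_\varepsilon$ are supported in the compact set $\{1\le r\le3\}$. As $\varepsilon\to0$, they converge smoothly to the Hamiltonian field of $F$ with respect to $d(r\alpha)$. In the product coordinates given by $r$ and the projection to $M$, this field is $X_0=F'(r)R_\alpha$.

Since $0\le F'\le1$, trajectories of $X_0$ of duration at most $T$ project to trajectories of $R_\alpha$ of duration at most $T$. Hence $\gamma(X_0)\le\gamma(R_\alpha)$. By Lemma 1,
$$h_{\rm top}(R_\alpha)\ge\gamma(R_\alpha)\ge\gamma(X_0)\ge\limsup_{\varepsilon\to0}\gamma(X_\varepsilon)\ge\frac{\log\lambda}{9\max f}.$$

Every contact form for $\xi$ is $\pm f\alpha_1$ for some $f>0$. Changing the sign reverses the Reeb flow and preserves its entropy. This proves the Theorem. ∎

**Remark (the bound $k\ge2$ is optimal).** The $(-2,3,7)$-pretzel knot is hyperbolic and is the closure of a positive braid. So its open book has pseudo-Anosov monodromy and supports the standard tight contact structure on $S^3$. Tightness forces $k\ge1$ [HKM]. The Hopf flow is a Reeb flow of this structure with zero entropy, so $k=1$ and the conclusion of the Theorem fails.
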